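\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{example}[defin]{Example}
\newtheorem{remar}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lemm}[defin]{Lemma}

\newcommand{\z}{\mathbb Z}
\newcommand{\tor}{\mathbb T}
\newcommand{\F}{\mathfrak F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\Per}{\mathsf{Per}}
\newcommand{\supp}{\mathsf{supp}}

\numberwithin{equation}{section}

\begin{document}

\title[Markers and nuclear dimension]{Markers and the optimal bound for the nuclear dimension of crossed products by a homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study crossed products by arbitrary homeomorphisms of finite-dimensional compact metric spaces, with no restriction on periodic points. We prove that the nuclear dimension of $C(X)\rtimes\z$ is at most $\dim X+1$. This replaces the quadratic estimate of Hirshberg and Wu by the optimal one: equality holds whenever the set of periodic points has the same dimension as $X$. The proof uses a system of markers which cuts every orbit, including the periodic ones.
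\end{abstract}

\maketitle

\section{Introduction}
Nuclear dimension, introduced by Winter and Zacharias \cite{WZ}, extends covering dimension to C*-algebras. One of the problems left open in their paper is its behavior under crossed products. The basic case is the algebra $C(X)\rtimes\z$ of a homeomorphism $T$ of a compact metric space of dimension $d$. Its nuclear dimension was shown to be finite by Toms and Winter \cite{TW} when $T$ is minimal, and by Szab\'o \cite{Sz} when $T$ is aperiodic. Hirshberg and Wu \cite{HW} removed all assumptions on $T$ and obtained the estimate
$$
\dn(C(X)\rtimes\z)\le 2d^2+6d+4
$$
(see \cite{HW2} for other acting groups). On the other hand, the identity map gives the value $d+1$, and $d+1$ is an upper bound for homeomorphisms of finite order \cite[Proposition 2.1]{HW}. By the recent preprint \cite{OAI}, finite nuclear dimension is at most one for separable algebras without elementary subquotients. This does not apply in the presence of a periodic orbit, which produces a matrix quotient. As far as we know, the optimal general bound has remained unknown. The goal of this paper is to show that it equals $d+1$.

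To explain the difficulty we need some terminology. A \emph{test set} in a unital C*-algebra is a finite self-adjoint set of contractions containing $1$. We write c.p.c.\ for ``completely positive contractive''. An \emph{order zero map} is a c.p.c.\ map which preserves orthogonality.

\begin{defin}\label{mono}
Let $\F$ be a test set in $\D$. A positive contraction $z\in\D$ is \emph{$(\F,\eps)$-monochromatic} if there are a finite-dimensional C*-algebra $F$, a c.p.c.\ map $\psi:\D\to F$ and an order zero map $\varphi:F\to\D$ such that
$$
\|za-\varphi\psi(a)\|\le\eps\qquad(a\in\F).
$$
If $\psi$ can be chosen unital, we say that $z$ is \emph{$(\F,\eps)$-flat}.
\end{defin}

By definition, $\dn\D\le n$ if the identity map of $\D$ can be approximated, on every test set, by a sum of $n+1$ maps $\varphi\psi$ as above. The summands are called colors. In the known estimates, the colors needed for space are multiplied by those needed for time, and then the colors needed for short periodic orbits are added. Saving even one color in such a count can be delicate, as the example of the Toeplitz algebra shows \cite{BW}. For further results of this kind, concerning extensions and graph algebras, see \cite{GT,ENSW,EFS}.

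Our approach resembles the construction of decisive Bratteli--Vershik models by Downarowicz and Karpel \cite{DK}. They use Krieger's markers where these exist, and add markers of another kind near short periodic orbits, so that \emph{every} orbit gets cut. They repeat this in rows of increasing scale, and make the exceptional set common to all rows small. We also cut every orbit, with markers which are elements of the crossed product. A long orbit is cut in time, while a short one is cut in frequency, i.e., in the spectrum of the implementing unitary. In each row the two kinds of markers are separated by a zone where that row is useless. We use $d+1$ rows, and arrange that no periodic orbit of bounded period lies in all these zones. One more row handles the remaining orbits. All the markers together cost one color, and what they leave costs $d+1$ colors.

Several ingredients come from elsewhere. The division into short and long orbits and the finite-dimensional marker lemma are from \cite{HW}. The projections in Lemma \ref{time} come from Berg's technique \cite{Be}. Using Lin's theorem on almost commuting matrices to recycle a color is the idea of Brake and Winter \cite{BW}, developed in \cite{GT,ENSW}. Lemma \ref{merge} is a general form of it. Boundaries in general position, as in Lemma \ref{genpos}, go back to Kulesza \cite{Ku} and Lindenstrauss \cite{Li}.

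\section{Preliminaries}
Let $T$ be a homeomorphism of a compact metric space $Y$. We write $A(Y)=C(Y)\rtimes\z$ and denote by $u$ the unitary with $ufu^*=f\circ T^{-1}$. An element has \emph{range at most $\rho$} if it equals $\sum_{|j|\le\rho}f_ju^j$ with $f_j\in C(Y)$. If $O$ is a closed invariant set, then $b|_O\in A(O)$ is the restriction of $b\in A(Y)$. The kernel of the restriction is $C_0(Y\setminus O)\rtimes\z$. Hence, for functions $0\le f\le1$,
\begin{equation}\label{local}
\|b|_O\|<\eta\ \Longrightarrow\ \|fb\|,\|bf\|<\eta\ \text{ whenever $\supp f$ is close enough to $O$.}
\end{equation}
If $O$ is an orbit of period $q$, then $A(O)\cong M_q(C(\tor))$, and $u^q$ corresponds to the variable $\zeta\in\tor$.

Every $z\in Y$ gives a representation of $A(Y)$ on $\ell^2(\z)$, in which $f$ acts by the sequence $f(T^jz)$ and $u$ is the shift. When a height $\ell$ is understood, $b[z]\in M_\ell$ denotes the compression of $b$ to the positions $0,\dots,\ell-1$. It is continuous in $z$, and unital completely positive in $b$. A \emph{tower} with base $Z$ and height $\ell$ consists of disjoint open sets $Z,TZ,\dots,T^{\ell-1}Z$. It determines a subalgebra $C_0(Z)\otimes M_\ell$ of $A(Y)$.

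A continuous function $f:Y\to[0,1]$ is \emph{$\delta$-slow} if $|f\circ T-f|\le\delta$. Slow functions are obtained by \emph{averaging}: $\frac1M\sum_{j<M}f\circ T^j$ is $\frac1M$-slow.

\begin{lemm}\label{slow}
Let $f_1,\dots,f_m$ be $\delta$-slow functions with zero pairwise products, and let $b$ be a contraction of range at most $\rho$. Put $b_\alpha=f_\alpha^{1/2}bf_\alpha^{1/2}$. If $f_\alpha$ vanishes outside some tower and on its base $Z$, we may instead take for $b_\alpha$ the element $z\mapsto(f_\alpha^{1/2}bf_\alpha^{1/2})[z]$ of $C_0(Z)\otimes M_\ell$. In either case
$$
\Bigl\|\sum_\alpha f_\alpha b-\sum_\alpha b_\alpha\Bigr\|\le(2\rho+1)\sqrt{\rho\delta}.
$$
\end{lemm}
\begin{proof}
Compare the coefficients of $u^j$ at a point $y$ with $f_\alpha(y)>0$. In the first sum the coefficient of $b$ is multiplied by $f_\alpha(y)$. In the second it is multiplied either by $(f_\alpha(y)f_\alpha(T^{-j}y))^{1/2}$ or by $0$. The latter happens only if $f_\alpha$ has a zero between $y$ and $T^{-j}y$. In both cases the difference is at most $\sqrt{\rho\delta}$.
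\end{proof}
Both sums depend contractively on $b$. So the lemma also applies, with an additional small error, to elements close to those of range at most $\rho$. It also shows that slow functions almost commute with such elements.

Let $\Pi_n(Y)$ be the closed invariant set of points of period at most $n$. Its orbit space is compact metrizable, of dimension at most $\dim Y$ (see \cite[Section 3]{HW}). We use two classical properties of a compact metric space of dimension at most $d$ (see \cite{En}).
\begin{enumerate}[(D1)]
\item Every open cover is refined by a finite closed cover which splits into $d+1$ families of pairwise disjoint sets.
\item Given $d+1$ pairs $(E_k^0,E_k^1)$ of disjoint closed sets, there are continuous functions $\lambda_k$ with values in $[0,1]$, equal to $0$ on $E_k^0$ and to $1$ on $E_k^1$, such that at every point some $\lambda_k$ equals $0$ or $1$.
\end{enumerate}

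\begin{lemm}\label{genpos}
Let $\dim X\le d$. There are finite partitions $\mathcal P_0,\dots,\mathcal P_d$ of $X$, of arbitrarily small mesh, with the following property. Let $\Sigma_i$ be the union of the boundaries of the atoms of $\mathcal P_i$. For every $M$ there are $\frac1M$-slow functions $h_0,\dots,h_d$ with sum $1$, such that $h_i(x)>0$ implies $T^jx\notin\Sigma_i$ for $|j|\le M$.
\end{lemm}
\begin{proof}
Let $S_i$ be the $\sigma$-compact invariant set of points whose orbits meet each of $\Sigma_0,\dots,\Sigma_i$, and let $S_{-1}=X$. Suppose that $\dim S_{i-1}\le d-i$. By the second separation theorem \cite{En}, every point has small neighborhoods whose boundaries meet $S_{i-1}$ in dimension at most $d-i-1$. We generate $\mathcal P_i$ by a finite cover of this kind. The countable sum theorem gives $\dim S_i\le d-i-1$. Thus $S_d=\emptyset$, so the open sets $\{x:T^jx\notin\Sigma_i\text{ for }|j|\le2M\}$ cover $X$. It remains to average a subordinate partition of unity.
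\end{proof}

We now recall some facts about order zero maps \cite{WZ0,Lo}.
\begin{enumerate}[(Z1)]
\item An order zero map on a unital algebra has the form $\varphi=\varphi(1)\pi$, where $\pi$ is a $*$-homomorphism into the bidual, commuting with $\varphi(1)$. For $g\in C_0(0,1]$ with $0\le g\le1$, the map $g(\varphi)=g(\varphi(1))\pi$ is again of order zero. Order zero maps correspond to $*$-homomorphisms of the cone over the domain.
\item Order zero maps with finite-dimensional domain lift along surjections.
\item For all $s$ and $\eps$ there is $\eta$ with the following property. Let $\dim F\le s$, let $\varphi:F\to\D$ be of order zero, and let $c$ be a positive contraction with $\|[c,\varphi(x)]\|\le\eta\|x\|$. Then there is an order zero map $\varphi':F\to\overline{c\D c}$ with $\|\varphi'(x)-c\varphi(x)\|\le\eps\|x\|$.
\end{enumerate}
Property (Z3) follows from (Z2) by passing to an ultraproduct.

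Fix a free ultrafilter $\omega$ on $\mathbb N$. ``For most $N$'' will mean ``for $N$ in a member of $\omega$''. We put
$$
\A(Y)=C(Y)_\omega\rtimes\z.
$$
This is the closure, in the ultrapower $A(Y)_\omega$, of the bounded sequences $(b^N)$ of \emph{uniformly bounded range}. It contains $A(Y)$ as the constant sequences. In this algebra we can make choices which depend on $N$, while the ranges and the matrix sizes do not.

Finally, we need a relative form of Definition \ref{mono}. Let $\theta$ be a unital $*$-homomorphism defined on a subalgebra of $\D$ containing $\F$. A positive contraction $z$ in the target algebra is $(\F,\eps)$-monochromatic \emph{along $\theta$} if $\|z\theta(a)-\varphi\psi(a)\|\le\eps$ for $a\in\F$, where $\varphi$ now takes values in the target algebra. By Arveson's extension theorem, it is enough to define $\psi$ on $C^*(\F)$. Taking adjoints, we see that $\|[z,\theta(a)]\|\le2\eps$.

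\section{Formulation of the main result}
Let $\Per(X,T)$ denote the set of all periodic points, and put $\dim\emptyset=-1$.

\begin{thm}\label{main}
For every homeomorphism $T$ of a compact metric space $X$,
$$
\dim\Per(X,T)+1\ \le\ \dn(C(X)\rtimes\z)\ \le\ \dim X+1.
$$
In particular, the nuclear dimension equals $\dim X+1$ whenever the set of periodic points has the same dimension as $X$.
\end{thm}
The first inequality is elementary, and is included to show that the second one is optimal. The next two sections prepare the proof of the second one.

\section{Markers in time and in frequency}
In this section $Y$ has finite dimension $d'$. We start from the following version of Krieger's lemma, due to Szab\'o. It follows from \cite[Lemma 4.1]{HW}, applied to the complement of $\Pi_{G_0}(Y)$.

\begin{thm}\label{krieger}
For every $H$ there is $G_0$, depending only on $H$ and $d'$, such that for every compact $K\subset Y\setminus\Pi_{G_0}(Y)$ there is a tower of height $H$ whose base $Z$ satisfies $K\subset\bigcup_{|j|\le G_0}T^jZ$.
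\end{thm}

Our first markers are bumps placed in such a tower. To make them flat, we let them rise and fall at places where the orbit repeats itself.

\begin{lemm}[Time markers]\label{time}
Let $\F\subset\A(Y)$ be a test set and let $\eps,\delta>0$. There is $G$ such that for every sequence of compact sets $K^N\subset Y\setminus\Pi_G(Y)$ there are $\delta$-slow functions $\beta^N$ satisfying:
\begin{enumerate}[(1)]
\item the element $\beta=(\beta^N)\in\A(Y)$ is $(\F,\eps)$-flat,
\item for every $y\in K^N$ there is $|j|\le G$ with $\beta^N(T^jy)=1$.
\end{enumerate}
\end{lemm}
\begin{proof}
Up to an arbitrarily small error, the members of $\F$ are represented by contractions of range at most some $\rho$. We choose a large integer $m$, then a large $L>\rho$, and then a small $\eta$. A \emph{window} is an interval of $3L$ integers. By the pigeonhole principle there is $H_0$ with the following property. For every $N$ and along every orbit, each interval of length $H_0$ contains disjoint windows $I_1<\dots<I_{2m}$ to which every $a^N$ ($a\in\F$) has the same compression up to $\eta$.

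Given such windows, we define projections $P_1\ge\dots\ge P_m$ on $\ell^2(\z)$. The projection $P_j$ equals $1$ between $I_j$ and $I_{2m+1-j}$, and $0$ before and after these two windows. On the pair formed by the $i$th positions of these windows it equals
$$
\begin{pmatrix}\sin^2\vartheta_i&\sin\vartheta_i\cos\vartheta_i\\ \sin\vartheta_i\cos\vartheta_i&\cos^2\vartheta_i\end{pmatrix}.
$$
Here $\vartheta_i=0$ on the first third of the window, $\vartheta_i=\pi/2$ on the last third, and $\vartheta_i$ is linear in between. Near the ends of the windows $P_j$ is locally equal to $0$ or $1$. On the pair of windows $a^N$ is, up to $\eta$, a direct sum of two copies of one matrix. Therefore $\|[P_j,a^N]\|\le C_\rho/L+2\eta$, where $C_\rho$ depends only on $\rho$.

Put $Q_j=P_j-P_{j+1}$, with $P_{m+1}=0$. Let $b$ be the diagonal of the operator $\frac1m\sum_jP_j=\sum_j\frac jmQ_j$. The sequence $b$ attains the value $1$, changes by at most $1/m$ in one step, and differs from that operator by at most $1/m$ in norm. So, for a suitable choice of the parameters, $1/m\le\delta$ and
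\begin{equation}\label{fold}
\Bigl\|b\,a^N-\sum_j\tfrac jm\,Q_ja^NQ_j\Bigr\|\le\eps/2\qquad(a\in\F).
\end{equation}

Let $H=(d'+1)H_0$ and $G=G_0+H$, with $G_0$ as in Theorem \ref{krieger}. Fix $N$, take the tower for $K^N$, and choose a compact $Z_0\subset Z$ with $K^N\subset\bigcup_{|j|\le G_0}T^jZ_0$. By (D1), there are $d'+1$ finite families of disjoint open sets $U\subset Z$, on each of which the matrices $a^N[z]$ vary by at most $\eta$. We can also find functions $\sigma_U\in C_c(U)$ with values in $[0,1]$ such that the sets $\{\sigma_U=1\}$ cover $Z_0$.

For $U$ in the $l$th family ($0\le l\le d'$), choose $z_U\in U$ and perform the above construction along its orbit, in the interval $[lH_0,(l+1)H_0)$. This gives $b_U$ and $Q_{U,j}$. We define, in $C_0(Z)\otimes M_H$,
$$
\beta^N=\sum_U\sigma_U\otimes b_U.
$$
This function is $\delta$-slow and satisfies (2). Let $F_U=\bigoplus_jQ_{U,j}M_HQ_{U,j}$, and put
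$$
\psi_U(a)=\bigoplus_jQ_{U,j}\,a[z_U]\,Q_{U,j},\qquad \varphi_U\Bigl(\bigoplus_jx_j\Bigr)=\sigma_U\otimes\sum_j\tfrac jmx_j.
$$
The maps $\psi_U$ are unital, and the maps $\varphi_U$ are of order zero. Different sets $U$ use orthogonal parts of the tower, so by \eqref{fold} the sum $\sum_U\varphi_U\psi_U(a^N)$ approximates $\beta^Na^N$.

It remains to make the finite-dimensional algebra independent of $N$. We group the sets $U$ according to the positions of their windows and according to the matrices $a^N[z_U]$ up to $\eta$. The number of groups is bounded independently of $N$. Within a group we add the maps $\varphi_U$ and keep only one of the maps $\psi_U$. Passing to the limit along $\omega$ gives (1).
\end{proof}

On a short periodic orbit there is no room for a bump. There we cut the spectrum of $u$ instead. Fix continuous functions $\kappa_0,\dots,\kappa_{d'}:\tor\to[0,1]$, supported on disjoint arcs and each attaining the value $1$.

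\begin{lemm}[Frequency markers]\label{freq}
Let $\F\subset\A(Y)$ be a test set, let $\eps>0$ and $n\ge1$. There are a multiple $p$ of $n!$ and central elements $\gamma_l=(\gamma_l^N)$ of $\A(Y)$, $0\le l\le d'$, given by functions $\gamma_l^N:Y\to[0,1]$ which are invariant on $\Pi_N(Y)$, such that
\begin{enumerate}[(1)]
\item the element $R=\sum_l\gamma_l\kappa_l(u^p)$ is $(\F,\eps)$-flat,
\item $\max_l\gamma_l^N=1$ on a neighborhood of $\Pi_n(Y)$,
\end{enumerate}
and for most $N$ and all $a\in\F$ the following hold:
\begin{enumerate}[(1)]
\setcounter{enumi}{2}
\item if some $\gamma_l^N$ is nonzero on an orbit $O\subset\Pi_N(Y)$, then $O$ factors onto an orbit $O'\subset\Pi_n(Y)$ (not depending on $a$), and the induced embedding $\iota:A(O')\to A(O)$ satisfies $\|\iota(a^N|_{O'})-a^N|_O\|\le\eps$,
\item if $O'$ has period $q\le n$, then $a^N|_{O'}\in M_q(C(\tor))$ varies by at most $\eps$ on every arc of length $2\pi q/p$.
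\end{enumerate}
\end{lemm}
\begin{proof}
Again we may assume that the ranges are at most $\rho$. Then $a^N|_{O'}$ is a trigonometric polynomial of degree at most $\rho$. So (4) holds, even with $\eps/2$, once $p$ is large.

Fix $N$ and a small $\eta$. By a \emph{tube} around an orbit $O'=\{y_j:j\in\z/q\z\}$ we mean a union of disjoint open sets $U_j\ni y_j$ with two properties: $TU_j$ meets no $U_i$ other than $U_{j+1}$, and the coefficients of the elements $a^N$ vary by at most $\eta$ on each $U_j$. Apply (D1) to the orbit space of $\Pi_n(Y)$. We get $d'+1$ finite families of disjoint closed invariant sets $E$ covering $\Pi_n(Y)$, each $E$ lying in a tube around some orbit $O'_E\subset\Pi_n(Y)$. Choose open neighborhoods of the sets $E$ inside these tubes, disjoint within each family.

Take a function equal to $1$ near $E$ and supported very close to $E$, and average it over $M=N!$ steps. We obtain a $\frac1M$-slow function $\gamma_E$ which equals $1$ near $E$, is supported in the chosen neighborhood, and is invariant on $\Pi_N(Y)$. Let $\gamma_l^N$ be the sum of the functions $\gamma_E$ over the $l$th family. The element $\gamma_l$ commutes with $u$, hence it is central. Condition (2) is clear. In (3), the orbit $O$ lies in one tube and visits its parts cyclically, so (3) holds if $\eta$ is small.

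For (1), we group the sets $E$ according to $l$, to the period $q$ of $O'_E$, and to the coefficients of the elements $a^N|_{O'_E}$ up to $\eta$. The number of groups is bounded independently of $N$. Fix a group, let $\gamma\in\A(Y)$ be given by the sum of its functions $\gamma_E$, and let $\pi:\A(Y)\to M_q(C(\tor))$ be the limit along $\omega$ of the restrictions to one of its orbits $O'_E$. For $f\in C(\z/q\z)$, let $\tilde f$ equal $f(j)$ on the parts $U_j$ of the tubes. Since $u\gamma\tilde fu^*=\gamma\,\widetilde{f(\cdot-1)}$ in $\A(Y)$, the formula $\Lambda(fu^j)=\gamma\tilde fu^j$ defines an order zero map $\Lambda:M_q(C(\tor))\to\A(Y)$. For small $\eta$ we have $\|\gamma a-\Lambda\pi(a)\|\le\eps/4$ for $a\in\F$.

The function $\kappa_l(\zeta^{p/q})$ is a sum of functions $v_\alpha$ supported on disjoint arcs of length at most $2\pi q/p$. Choose a point $\zeta_\alpha$ in each arc. The unital map $a\mapsto\bigoplus_\alpha\pi(a)(\zeta_\alpha)$ and the order zero map $\bigoplus_\alpha x_\alpha\mapsto\Lambda(\sum_\alpha v_\alpha x_\alpha)$ approximate $\gamma\kappa_l(u^p)a$. Groups with the same $l$ are orthogonal because their functions $\gamma$ are. Groups with different $l$ are orthogonal because the functions $\kappa_l$ are. Taking the direct sum proves (1).
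\end{proof}

\section{Merging two rows}
Markers from different rows will overlap. The next lemma shows that they can nevertheless share one color, provided that the later row is much finer than the earlier one.

\begin{lemm}\label{merge}
Let $y\in\D$ be $(\F,\eps)$-flat, where $\eps<1/4$. There are a test set $\F'\supset\F\cup\{y\}$ and $\eta>0$ such that, whenever $z$ is $(\F',\eta)$-monochromatic along some $\theta$, the element
$$
\theta(y)+(1-\theta(y))^{1/2}z\,(1-\theta(y))^{1/2}
$$
is $(\F,12\sqrt\eps)$-monochromatic along $\theta$.
\end{lemm}
Roughly speaking, we split $z$ into two orthogonal parts. One lies where $y$ is not small, and is added to $y$. The other is almost orthogonal to $y$, and keeps its own approximation. The splitting comes from Lin's theorem \cite{Lin}, in the following form: normal elements of an ultraproduct of finite-dimensional C*-algebras lift to sequences of normal elements.

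\begin{proof}
Let $(F,\psi,\varphi)$ witness the flatness. Put $y_0=\varphi(1)$, $\delta=\sqrt\eps$ and $g(\tau)=\min(1,\tau/\delta)$. Then $\|y-y_0\|\le\eps$, so $\|y_0a-\varphi\psi(a)\|\le2\eps$. Multiplying by $g(y_0)/y_0$, we get
\begin{equation}\label{gflat}
\|g(y_0)a-g(\varphi)(\psi(a))\|\le2\delta\qquad(a\in\F).
\end{equation}
Let $\D_0=C^*(\F,y,\varphi(F))$. Take increasing test sets $\F_n\supset\F\cup\{y\}$ which generate $\D_0$ and whose union is dense in its unit ball. Suppose that the assertion fails for each pair $(\F_n,1/n)$, as witnessed by $\theta_n$, $z_n$ and $(F_n,\psi_n,\varphi_n)$. Moving scalars from $\varphi_n$ to $\psi_n$, we may assume that $\varphi_n$ has norm one on every simple summand of $F_n$. By (Z1), we then have $\|\varphi_n(x)\varphi_n(x')\|=\|xx'\|$.

We pass to ultraproducts and omit $\theta$ from the notation. With $\mathbf F=\prod_\omega F_n$, we obtain an order zero map $\Phi$ on $\mathbf F$, a c.p.c.\ map $\Psi:\D_0\to\mathbf F$ and an element $z$ such that $zb=\Phi\Psi(b)$ for all $b\in\D_0$. In particular, $z$ commutes with $\D_0$. We replace $z$ by $(1-y_0)z$ and $\Psi(b)$ by $\Psi((1-y_0)^{1/2}b(1-y_0)^{1/2})$. The element to be approximated is now within $\eps$ of $y_0+z$, and $y_0+z\le1$.

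The map $\Phi\Psi$ preserves orthogonality, hence by our normalization so does $\Psi$. Thus $\Psi(b)=\Theta(s\otimes b)$, where $\Theta:C_0(0,1]\otimes\D_0\to\mathbf F$ is a $*$-homomorphism and $s$ is the coordinate function. Put $\Psi_1(b)=\Theta((s-\delta)_+\otimes b)$ and $W=\Psi_1(1)$. Then $\|\Phi(W)-z\|\le\delta$. Multiplying the identity $\Phi(\Psi(1))b=\Phi\Psi(b)$ by values of the homomorphism associated with $\Phi$ in (Z1), we obtain
\begin{equation}\label{module}
\Phi(xW)\,b=\Phi(x\Psi_1(b)),\qquad b\,\Phi(Wx)=\Phi(\Psi_1(b)x)\qquad(x\in\mathbf F,\ b\in\D_0).
\end{equation}

We claim that there is a projection $P\in\mathbf F$ such that
\begin{enumerate}[(i)]
\item $P$ commutes with $W$ and with $\Psi_1(b)$ for $b\in C^*(\varphi(F))$,
\item $(1-P)\Psi_1((y_0-2\delta)_+)=0$,
\item $P\Psi_1(g(y_0)b)=P\Psi_1(b)$ for $b\in\D_0$.
\end{enumerate}
Define a $*$-homomorphism $\Xi:C_0((0,1]^2)\otimes F\to\mathbf F$ by $\Xi(f_1\otimes f_2\otimes x)=\Theta(f_1\otimes f_2(\varphi)(x))$, and denote the coordinates by $(s,\tau)$. Lift the order zero map $x\mapsto\Xi(s\tau\otimes x)$ to the algebras $F_n$. The associated homomorphisms take values in $F_n$, because these algebras are finite-dimensional. They give a $*$-homomorphism $\pi:F\to\mathbf F$ with $\pi(x)\Xi(f\otimes x')=\Xi(f\otimes xx')$.

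Let $e_{ij}$ be matrix units of a simple summand of $F$. The function $s\tau(s+\sqrt{-1}\,\tau)$ embeds $(0,1]^2$ in $\mathbb C\setminus\{0\}$ and generates $C_0((0,1]^2)$. Its image under $f\mapsto\Xi(f\otimes e_{11})$ is a normal element of $\pi(e_{11})\mathbf F\pi(e_{11})$. Lift it to normal elements of the corresponding corners of the algebras $F_n$. Take their spectral projections for a small closed neighborhood of the image of $[\delta,1]\times[2\delta,1]$. We obtain a projection $P_1\le\pi(e_{11})$ commuting with all $\Xi(f\otimes e_{11})$.

Let $P$ be the sum of the projections $\pi(e_{i1})P_1\pi(e_{1i})$ over all $i$ and all summands. Then $P$ commutes with the image of $\Xi$, and
\begin{itemize}
\item $P\,\Xi(f\otimes1)=\Xi(f\otimes1)$ if $f$ is supported in $[\delta,1]\times[2\delta,1]$,
\item $P\,\Xi(f\otimes1)=P$ if $f=1$ on $[\delta/2,1]\times[\delta,1]$,
\item $P\,\Xi(f\otimes1)=0$ if $f=0$ on $[\delta/2,1]\times[\delta,1]$.
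\end{itemize}
The first property gives (ii). By the second, $PW$ is the product of $P$ and a self-adjoint element of the image of $\Xi$, which gives (i). The second and third together give (iii).

Put $z'=\Phi(PW)$ and $z''=\Phi((1-P)W)$. These are orthogonal positive elements with sum $\Phi(W)$. By \eqref{module} and (i)--(iii), $z'$ commutes with $C^*(\varphi(F))$, $z'g(y_0)=z'$, and $z''(y_0-2\delta)_+=0$. Hence
$$
y'=(y_0-2\delta)_++z'
$$
is a positive contraction which commutes with $C^*(\varphi(F))$, is orthogonal to $z''$, and satisfies $y'g(y_0)=y'$. The sum $y'+z''$ is within $4\delta$ of the element to be approximated. The map $\varphi'=y'g(\varphi)$ is of order zero, and by \eqref{gflat}, $\|y'a-\varphi'\psi(a)\|\le2\delta$ for $a\in\F$.

We turn to $z''a=\Phi((1-P)\Psi_1(a))$. By (iii), \eqref{gflat} and (i), we have $\|P\Psi_1(a)(1-P)\|\le2\delta$, and the same holds for $a^*$. Lift $(1-P)W$ to positive elements of the algebras $F_n$. Let $E_n$ be their spectral projections for $(\eps,\infty)$, and let $E=(E_n)$. Then $\eps E\le(1-P)W$, so $E\le1-P$ and $\Phi(E)$ is orthogonal to $y'$. Moreover, $\Psi_1(a)\Psi_1(a)^*\le W$ implies $\|(1-P-E)\Psi_1(a)\|\le\delta$, and again the same holds for $a^*$. Altogether,
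$$
\|z''a-\Phi(E\Psi_1(a)E)\|\le4\delta\qquad(a\in\F).
$$

Finally, we return to the individual indices $n$. The map $\Psi_1$ is represented by c.p.c.\ maps into $F_n$ (compressions of the modified $\psi_n$ by contractions). On $E_nF_nE_n$ we replace $\varphi_n$ by $(\varphi_n-\delta)_+$, at the cost of $\delta$. Since $y'\Phi(E)=0$, the map $\varphi'$ takes values in the ultraproduct of the hereditary subalgebras orthogonal to $(\varphi_n(E_n)-\delta)_+$. By (Z2), it lifts to order zero maps into these subalgebras. We have obtained approximations through $F\oplus E_nF_nE_n$, with order zero upward maps and with errors whose limit is at most $11\delta$. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
The set $\Per(X,T)$ is a countable union of compact sets $K$ such that, for some $q$, the map $T^q$ is the identity on $K$ and the sets $K,\dots,T^{q-1}K$ are disjoint. For each of them, $M_q(C(K\times\tor))$ is a quotient of $A(X)$. Its nuclear dimension is $\dim K+1$, and nuclear dimension does not increase under quotients \cite{WZ}. The first inequality follows from the countable sum theorem.

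For the second one, let $d=\dim X<\infty$. Fix a test set $\F\subset A(X)$ and $\eps\in(0,1)$. We write $O(\eps)$ for quantities bounded by $C\eps$, where $C$ depends only on $d$.

\medskip
\emph{Step 1: the first $d+1$ rows.} Let $Y=X\times[0,1]^{d+1}$, with $T$ acting on the first factor. Let $t_1,\dots,t_{d+1}$ be the additional coordinates. The coordinate $t_k$ will serve as a switch between the two kinds of markers in row $k$. We regard $A(X)$ as a subalgebra of $\A(Y)$.

We will construct positive contractions $y_1,\dots,y_{d+1}\in\A(Y)$. Write
$$
B_{i,j}=(1-y_i)^{1/2}\cdots(1-y_j)^{1/2}(1-y_j)^{1/2}\cdots(1-y_i)^{1/2},\qquad B_{i,i-1}=1,
$$
and, for $a\in A(X)$,
$$
w_k=B_{k+1,d+1},\qquad a_k=B_{1,k-1}^{1/2}\,a\,B_{1,k-1}^{1/2},\qquad \bar a=a_{d+2}.
$$
Put $\F_1=\F$, and choose $\eps_1$ with $12\sqrt{\eps_1}\le\eps$. We also take $\eps_1$ so small that the following holds. If $d+2$ positive contractions commute up to $2\eps_1$ with each other and with $\F$, then the factors in expressions of the above form can be rearranged at a cost of at most $\eps$. Our elements will commute in this way, so that
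\begin{equation}\label{rearr}
\|\bar a-w_k(1-y_k)a_k\|\le\eps\qquad(a\in\F,\ 1\le k\le d+1).
\end{equation}

Suppose that $\F_k$ and $\eps_k$ are given. Choose $\delta_k\le\eps$ so small that Lemma \ref{slow} holds with error at most $\eps$ for $3\delta_k$-slow functions and the members of $\F_k$. Further smallness conditions on $\delta_k$, depending only on the earlier rows, will appear in Step 3. Let $n_k\ge n_{k-1}$ (with $n_0=1$) be at least the number $G$ given by Lemma \ref{time} for $\F_k,\eps_k,\delta_k$. Lemma \ref{freq}, applied to $\F_k,\eps_k,n_k$, gives $p_k$ and $R_k$.

For $N\ge n_k$, Lemma \ref{freq}(2) and compactness of the cube provide disjoint closed invariant sets $E_k^0,E_k^1\subset\Pi_N(X)$ such that
\begin{itemize}
\item $E_k^0$ is a neighborhood of $\Pi_{n_k}(X)$ in $\Pi_N(X)$,
\item $\max_l\gamma_l^N=1$ on $(\Pi_N(X)\setminus E_k^1)\times[0,1]^{d+1}$, where the $\gamma_l$ are the weights of $R_k$.
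\end{itemize}
Let $\beta_k$ be given by Lemma \ref{time} for the sets $K^N=\overline{\Pi_N(X)\setminus E_k^0}\times[0,1]^{d+1}$. (For $N<n_k$ all these sets are taken empty.) We define
$$
y_k=(1-2t_k)_+R_k+(2t_k-1)_+\beta_k.
$$
The two coefficients are central and orthogonal, so $y_k$ is $(\F_k,\eps_k)$-flat.

Let $\F_k'$ and $\eta_k$ be given for $y_k$ by Lemma \ref{merge}. Let $\F_{k+1}$ be a test set containing $\F_k'$, $\beta_k$ and the elements $a_{k+1}$ for $a\in\F$. Choose $\eps_{k+1}\le\min(\eps_k,\delta_k)$ with $12\sqrt{\eps_{k+1}}\le\eta_k$. After row $d+1$ we also have $\F_{d+2}$ and $\eps_{d+2}$, and we choose $\delta=\delta_{d+2}$ by the same rules.

\medskip
\emph{Step 2: setting the switches.} For each $N$, apply (D2) to the pairs $(E_k^0,E_k^1)$ in the orbit space of $\Pi_N(X)$. We get an invariant continuous map $\lambda^N:\Pi_N(X)\to[0,1]^{d+1}$ such that on every orbit one of the following holds for some $k$:
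\begin{enumerate}[(a)]
\item $\lambda^N_k=0$, and the orbit misses $E_k^1$;
\item $\lambda^N_k=1$, and the orbit misses $E_k^0$.
\end{enumerate}
Extend $\lambda^N$ continuously to $X$ and average it. This does not change it on $\Pi_N(X)$, and makes it as slow as we wish.

Let $\mathcal C\subset C(Y)_\omega$ be a separable invariant C*-subalgebra containing $C(X)$, such that $\F_{d+2}\subset\mathcal C\rtimes\z$. Fix a countable dense set of elements $f=(f^N)$ of $\mathcal C$. We make $\lambda^N$ so slow that the first $N$ of them satisfy
$$
|f^N(x,\lambda^N(x))-f^N(x,\lambda^N(Tx))|\le1/N\qquad(x\in X).
$$
Then the substitution $t=\lambda^N(x)$ defines an equivariant homomorphism $\mathcal C\to C(X)_\omega$. Hence it gives a unital $*$-homomorphism
$$
\theta:\mathcal C\rtimes\z\to\A(X),
$$
which is the identity on $A(X)$. We identify an orbit $O\subset\Pi_N(X)$ with the orbit $O\times\{\lambda^N(O)\}$ in $Y$. Then $\theta(b)^N|_O$ and $b^N|_O$ agree up to errors which tend to zero along $\omega$, uniformly in $O$. From now on, $\bar a$ and $w_k$ also denote their images under $\theta$, and we omit the superscript $N$ when $N$ is fixed.

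\medskip
\emph{Step 3: near a periodic orbit.} We claim that, for most $N$, every orbit $O\subset\Pi_N(X)$ has a neighborhood $U_O\subset X$ with the following property.
\begin{enumerate}
\item[($*$)] For every $3\delta$-slow function $f$ supported in $U_O$ there are a finite-dimensional $F$, a c.p.c.\ map $\psi_f:A(X)\to F$ and an order zero map $\varphi_f:F\to\overline{fA(X)f}$ such that $\|f^{1/2}\bar af^{1/2}-\varphi_f\psi_f(a)\|=O(\eps)$ for $a\in\F$.
\end{enumerate}
Let $k$ be a row for which (a) or (b) holds on $O$. We first find a c.p.c.\ map $\psi:A(Y)\to F$ and an order zero map $\varphi:F\to A(O)$ such that
\begin{enumerate}[(I)]
\item $\|((1-y_k)b)|_O-\varphi\psi(b)\|=O(\eps)$ for $b\in\F_k$,
\item $\dim F\le s_k$, and for every $\eta$ the image of the unit ball of $F$ lies within $\eta$ of contractions of range at most $\rho_k(\eta)$, where $s_k$ and $\rho_k$ depend only on the rows $1,\dots,k$,
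\item $\varphi(F)$ commutes with $u^{p_j}$ for every $j>k$ such that $R_j|_O\ne0$.
\end{enumerate}

In case (a) we have $y_k|_O=\sum_lc_l\kappa_l(u^{p_k})$, with scalars $c_l\in[0,1]$ one of which equals $1$. Let $O'$, of period $q\le n_k$, and $\iota$ be given by Lemma \ref{freq}(3) for row $k$. Then $(1-y_k)|_O=\iota(v)$, where the scalar function $v\in C(\tor)$ vanishes at $p_k/q$ equally spaced points. These zeros split $v$ into orthogonal functions $v_\alpha$ supported on arcs of length $2\pi q/p_k$. Choose points $\zeta_\alpha$ in these arcs, and put
$$
\psi(b)=\bigoplus_\alpha b|_{O'}(\zeta_\alpha),\qquad \varphi\Bigl(\bigoplus_\alpha x_\alpha\Bigr)=\iota\Bigl(\sum_\alpha v_\alpha x_\alpha\Bigr).
$$
Lemma \ref{freq}(3),(4) gives (I). All possible functions $v_\alpha$ form an equicontinuous family, which gives (II). Condition (III) holds because $u^q$ is central in $A(O')$ and $q$ divides every $p_j$ with $j>k$.

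In case (b) we have $y_k|_O=\beta_k|_O$, and this function attains the value $1$ in every interval of $2n_k+1$ consecutive times. If $R_j|_O=0$ for all $j>k$, let $O'=O$ and let $\iota$ be the identity. Otherwise, take $O'$ and $\iota$ from Lemma \ref{freq}(3) for the least $j>k$ with $R_j|_O\neq0$. The set $\F_j$ contains $\beta_k$ and $\F_k$, and $\eps_j\le\delta_k$. So, in both situations, the $\delta_k$-slow function $v=(1-\beta_k-\delta_k)_+$ has a zero on $O'$ in every interval of length $2n_k+1$.

The zeros of $v$ cut $O'$ into towers with one-point bases and heights at most $2n_k+1$. By Lemma \ref{slow}, for $b\in\F_k$ the element $(vb)|_{O'}$ is within $\eps$ of the sum of the compressions of $v^{1/2}bv^{1/2}$ to these towers. We group the towers according to their heights and to these compressions up to $\eps$. The number of groups is bounded in terms of $n_k$, $|\F_k|$ and $\eps$. Let $F$ have one matrix summand for each group, and let $\psi$ consist of the compressions of $v^{1/2}(\cdot)v^{1/2}$ to one tower from each group. Let $\varphi$ repeat each matrix on all towers of its group and then apply $\iota$. Conditions (I) and (II) follow. If $O'$ was taken from row $j$, then its period divides $p_{j'}$ for all $j'\ge j$. This gives (III).

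Let $\eta^*$ be given by (Z3) for $s_k$ and $\eps$. For $j>k$, the element $y_j|_O$ is either a $\delta_j$-slow function, or a function of $u^{p_j}$ which commutes with $\varphi(F)$ by (III). By (II), if the numbers $\delta_j$ ($j>k$) are small enough in terms of $\eta^*$ and $\rho_k$, then
$$
\|[w_k|_O,\varphi(x)]\|\le\tfrac14\eta^*\|x\|\qquad(x\in F).
$$

Lift $\varphi$ to an order zero map $\tilde\varphi:F\to A(X)$. Up to $\eta$ and modulo the kernel of the restriction to $O$, the image of the unit ball under $\tilde\varphi$ consists of elements of range at most $\rho_k(\eta)$, with coefficients bounded by $1$. We fix $\eta$ much smaller than $\eta^*$. We require $\delta$ to be so small that square roots of $3\delta$-slow functions almost commute with such elements, and also with $w_k$. All these conditions on $\delta_j$ and $\delta$ involve only earlier rows, and do not depend on $N$ or $O$.

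By \eqref{local}, if $U_O$ is small enough and $f$ is as in ($*$), then $c=f^{1/2}w_kf^{1/2}$ satisfies $\|[c,\tilde\varphi(x)]\|\le\eta^*\|x\|$. Let $\varphi_f$ be the map given by (Z3), and let $\psi_f(a)=\psi(a_k)$. For $a\in\F$ we have $a_k\in\F_k$. Using (I), \eqref{rearr} and \eqref{local} again, we get, with errors $O(\eps)$,
$$
\varphi_f\psi_f(a)\approx fw_k\,\tilde\varphi\psi(a_k)\approx f\bar a\approx f^{1/2}\bar af^{1/2}.
$$
This proves ($*$).

\medskip
\emph{Step 4: the last row.} Let $G$ be given by Lemma \ref{time} for the space $X$ and the data $\theta(\F_{d+2}),\eps_{d+2},\delta$. Put $H=4G+2$ and fix an integer $M\ge\max(H/\eps,1/\delta)$. The number $G$ does not depend on $N$. This is the reason for working with all $N$ at once.

Consider any $N\ge G$ for which Step 3 applies. By (D1), we cover $\Pi_N(X)$ by $d+1$ finite families $\mathcal E_0,\dots,\mathcal E_d$ of disjoint closed invariant sets $E$, each contained in some $U_O$. Choose open sets $U_E$ with $E\subset U_E\subset U_O$, disjoint within each family. Averaging a partition of unity near $\Pi_N(X)$, we obtain $\frac1M$-slow functions $g_E$ such that
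\begin{itemize}
\item $T^j(\supp g_E)\subset U_E$ for $|j|\le H$,
\item $\chi=\sum_Eg_E$ is $\frac1M$-slow and equals $1$ on an open neighborhood $V$ of $\Pi_N(X)$.
\end{itemize}
Put $K^N=\bigcup_{|j|\le G+1}T^j(X\setminus V)$. This compact set misses $\Pi_G(X)$. For the remaining $N$ put $K^N=\emptyset$. Let $\beta\in\A(X)$ be given by Lemma \ref{time} for these sets.

We now merge the rows, starting from the finest one. Put $r_{d+2}=\beta$ and
$$
r_k=\theta(y_k)+(1-\theta(y_k))^{1/2}r_{k+1}(1-\theta(y_k))^{1/2}.
$$
By Lemma \ref{merge} and downward induction, $r_k$ is $(\F_k,12\sqrt{\eps_k})$-monochromatic along $\theta$. In particular, $r=r_1$ is $(\F,\eps)$-monochromatic along $\theta$. The element $1-r$ is the symmetric product of the elements $1-\theta(y_k)$ and $1-\beta$. So, by the choice of $\eps_1$, we have $\|(1-r)a-(1-\beta)\bar a\|\le\eps$ for $a\in\F$.

Using (Z2), we fix one $N$ for which all the preceding estimates hold in $A(X)$, up to an additional $\eps$. We then have a c.p.c.\ map $\psi_*$ from $A(X)$ to a finite-dimensional algebra, and an order zero map $\varphi_*$ back to $A(X)$, such that
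\begin{equation}\label{red}
\|a-\varphi_*\psi_*(a)-(1-\beta)\bar a\|=O(\eps)\qquad(a\in\F).
\end{equation}

\medskip
\emph{Step 5: the remaining $d+1$ colors.} Put $w=(1-\beta-\delta)_+$. This is a $\delta$-slow function vanishing on a neighborhood of $\{\beta=1\}$. Take partitions $\mathcal P_i$ and $\frac1M$-slow functions $h_i$ from Lemma \ref{genpos}, with a mesh to be specified. Let $C_i$ be the union of the atoms of $\mathcal P_i$ which meet $\{\beta=1\}$. If the mesh is small, then $w=0$ on $C_i$. By the definition of $K^N$, every point with $\chi<1$ visits $C_i$ within $2G+1$ steps, both in the past and in the future.

Fix $i$. Consider a sequence $P_0,\dots,P_\ell$ of atoms of $\mathcal P_i$, with $1\le\ell\le H$, in which exactly the first and the last atom lie in $C_i$. Let
$$
Z=\bigcap_{j=0}^\ell T^{-j}(\mathrm{int}\,P_j).
$$
The nonempty sets $Z$ are bases of pairwise disjoint towers, of the respective heights $\ell$. Put
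$$
\sigma_Z(z)=\min_{0\le j\le\ell}\bigl(h_i(1-\chi)\bigr)(T^jz)\qquad(z\in Z).
$$
The function $h_i$ vanishes on the boundary of $Z$, so $\sigma_Z\in C_0(Z)$. Define $f_Z(T^jz)=\sigma_Z(z)w(T^jz)$ for $0\le j<\ell$, and $f_Z=0$ outside the tower. Since $w=0$ on $C_i$, any sum of distinct functions $f_Z$ is $\delta$-slow. Every point at which $h_i(1-\chi)w>0$ lies in one of the towers, and $h_i(1-\chi)$ varies by at most $2H/M\le2\eps$ along a tower. Hence
\begin{equation}\label{towers}
0\le h_i(1-\chi)w-\sum_Zf_Z\le2\eps.
\end{equation}

We say that $Z$ is \emph{attached} to $E\in\mathcal E_i$ if its tower meets $\supp g_E$. If the mesh is small, then the closure of such a tower lies in $U_E$. In particular, no $Z$ is attached to two sets $E$. Put
$$
f_E=g_Ew+\sum_{Z\text{ attached to }E}f_Z.
$$
This is a $3\delta$-slow function supported in $U_E$, and it is at most $1$ because $g_E\le\chi$. The functions $f_E$ ($E\in\mathcal E_i$), together with the functions $f_Z$ for unattached $Z$, have zero pairwise products. Let $f^{(i)}$ be their sum. By Lemma \ref{slow}, for $a\in\F$ the element $f^{(i)}\bar a$ is within $O(\eps)$ of the orthogonal sum of the elements
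$$
f_E^{1/2}\bar af_E^{1/2}\qquad\text{and}\qquad z\mapsto\sigma_Z(z)\,(w^{1/2}\bar aw^{1/2})[z]\quad(Z\text{ unattached}).
$$

Elements of the first kind are approximated by ($*$). For those of the second kind, choose $z_Z\in Z$, and use the c.p.c.\ map $a\mapsto(w^{1/2}\bar aw^{1/2})[z_Z]$ followed by the order zero map $x\mapsto\sigma_Z\otimes x$. The error is at most $\eps$ if the mesh is small. All these order zero maps, as well as all the errors, lie in mutually orthogonal subalgebras. Taking direct sums, we get a c.p.c.\ map $\psi_i$ and an order zero map $\varphi_i$ with
$$
\|f^{(i)}\bar a-\varphi_i\psi_i(a)\|=O(\eps)\qquad(a\in\F).
$$

By \eqref{towers}, $\sum_if^{(i)}$ is within $O(\eps)$ of $\chi w+(1-\chi)w=w$, and hence of $1-\beta$. Together with \eqref{red}, this yields
$$
\Bigl\|a-\varphi_*\psi_*(a)-\sum_{i=0}^d\varphi_i\psi_i(a)\Bigr\|=O(\eps)\qquad(a\in\F).
$$
We have used $d+2$ colors. Since $\F$ and $\eps$ were arbitrary, $\dn A(X)\le d+1$.
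\end{proof}

\begin{remar}
The upper bound also holds for $C_0(X)\rtimes\z$, where $X$ is locally compact and second countable. Indeed, the one-point compactification of $X$ has the same dimension, and nuclear dimension does not increase under passing to an ideal \cite{WZ}.
\end{remar}

\section{Examples}
\begin{example}
Let $T$ be a homeomorphism of a compact $d$-dimensional manifold which is the identity on some ball. Then $\dn(C(X)\rtimes\z)=d+1$, whatever the dynamics outside the ball. The same value is obtained for the product of the identity map of $[0,1]^d$ with any subshift having a periodic point.
\end{example}

\begin{example}
Let $\Gamma$ be a countable abelian group of finite torsion-free rank $r$, and let $\z$ act on $\Gamma$ by any automorphism. The dual group $\widehat\Gamma$ has dimension $r$, and $C^*(\Gamma\rtimes\z)=C(\widehat\Gamma)\rtimes\z$. Therefore
$$
\dn C^*(\Gamma\rtimes\z)\le r+1.
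$$
The right-hand side is the Hirsch length of $\Gamma\rtimes\z$. For the Baumslag--Solitar groups $\z[1/n]\rtimes\z$ we get the bound $2$, and for the groups $\z^2\rtimes\z$ the bound $3$. The estimate of \cite{HW} gives $12$ and $24$, respectively.
\end{example}

\begin{example}
Neither inequality in Theorem \ref{main} is an equality in general. For a minimal homeomorphism of an infinite finite-dimensional space, the lower bound is $0$, while the nuclear dimension is $1$ by \cite{TW,OAI}. So the theorem gives the best bound in terms of $\dim X$, but we do not claim a formula for every individual system. Such a formula would have to take non-periodic orbits into account. For instance, a nontrivial translation of $\mathbb R^d$ has no periodic points, yet its crossed product is stably isomorphic to $C_0(\mathbb R^{d-1}\times\tor)$ and has nuclear dimension $d$.
\end{example}

\begin{thebibliography}{99}
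\bibitem{Be} I. D. Berg, \emph{On approximation of normal operators by weighted shifts}, Michigan Math. J. 21 (1974), 377--383.
\bibitem{BW} L. Brake and W. Winter, \emph{The Toeplitz algebra has nuclear dimension one}, Bull. Lond. Math. Soc. 51 (2019), 554--562.
\bibitem{DK} T. Downarowicz and O. Karpel, \emph{Decisive Bratteli--Vershik models}, arXiv:1704.04447.
\bibitem{En} R. Engelking, \emph{Theory of Dimensions, Finite and Infinite}, Heldermann, 1995.
\bibitem{EFS} S. Evington, G. Faurot and C. Schafhauser, \emph{The nuclear dimension of extensions and graph C*-algebras}, arXiv:2611.03082.
\bibitem{ENSW} S. Evington, A. C. S. Ng, A. Sims and S. White, \emph{Nuclear dimension of extensions of commutative C*-algebras by Kirchberg algebras}, arXiv:2409.12872.
\bibitem{GT} R. Gardner and A. Tikuisis, \emph{The nuclear dimension of extensions of commutative C*-algebras by the compact operators}, preprint, 2022.
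\bibitem{HW} I. Hirshberg and J. Wu, \emph{The nuclear dimension of C*-algebras associated to homeomorphisms}, with an appendix by G. Szab\'o, Adv. Math. 304 (2017), 56--89; arXiv:1509.01508.
\bibitem{HW2} I. Hirshberg and J. Wu, \emph{Long thin covers and nuclear dimension}, preprint, 2023.
\bibitem{Ku} J. Kulesza, \emph{Zero-dimensional covers of finite-dimensional dynamical systems}, Ergodic Theory Dynam. Systems 15 (1995), 939--950.
\bibitem{Lin} H. Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. 13, Amer. Math. Soc., 1997, 193--233.
\bibitem{Li} E. Lindenstrauss, \emph{Lowering topological entropy}, J. Anal. Math. 67 (1995), 231--267.
\bibitem{Lo} T. A. Loring, \emph{Lifting Solutions to Perturbing Problems in C*-Algebras}, Fields Inst. Monogr. 8, Amer. Math. Soc., 1997.
\bibitem{OAI} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, September 2026, github.com/openai/math.
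\bibitem{Sz} G. Szab\'o, \emph{The Rokhlin dimension of topological $\z^m$-actions}, Proc. Lond. Math. Soc. 110 (2015), 673--694.
\bibitem{TW} A. S. Toms and W. Winter, \emph{Minimal dynamics and K-theoretic rigidity: Elliott's conjecture}, Geom. Funct. Anal. 23 (2013), 467--481.
\bibitem{WZ0} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009), 311--324.
\bibitem{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of C*-algebras}, Adv. Math. 224 (2010), 461--498.
\end{thebibliography}

\end{document}
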